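# Multiplicative structures on the Brown–Peterson spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at each prime $p\ge5$ the Brown–Peterson spectrum is an $\mathbb E_{p+1}$-ring and an $\mathbb E_p$-$\mathrm{MU}$-algebra. In particular, for every $n$ it is an $\mathbb E_n$-ring at all but finitely many primes. This answers in the negative Senger's question of whether its coherence is independent of $p$.

## 1. Introduction

Complex bordism is an $\mathbb E_\infty$-ring for geometric reasons. Its $p$-local summand $\mathrm{BP}$ is cut out by a condition on formal group laws, and it has been hard to tell how much commutativity survives. May asked whether all of it does. Lawson [Law18] at $p=2$ and Senger [Sen24] at odd primes showed that it does not: $\mathrm{BP}$ is not an $\mathbb E_{2(p^2+2)}$-ring. In the other direction, Basterra and Mandell [BM13] constructed an $\mathbb E_4$-structure, which is the best bound in the literature.

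Only the upper bound grows with the prime. Writing $\mathrm{coh}_{\mathrm{BP}}(p)$ for the largest $n$ such that $\mathrm{BP}$ is an $\mathbb E_n$-ring, Senger asked whether this function is constant [Sen24, Question 1.5]. We show that it is unbounded.

**Theorem 1.1.** *For $p\ge5$ the multiplication on $\mathrm{BP}$ refines to an $\mathbb E_{p+1}$-ring structure.*

Senger raises the same issue for complex orientations of $\mathrm{BP}$, where the known lower bound was again $4$.

**Theorem 1.2.** *For $p\ge5$ there is an $\mathbb E_p$-$\mathrm{MU}$-algebra structure on $\mathrm{BP}$ whose unit is Quillen's orientation.*

There is no $\mathbb E_{2p+3}$-map $\mathrm{MU}\to\mathrm{BP}$ [Sen24, Theorem 1.3]. The greatest coherence of an orientation of $\mathrm{BP}$ therefore lies between $p$ and $2p+2$.

Both theorems come from a general construction of quotients. Call a graded group, or a spectrum, *sparse* if it, or its homotopy, is concentrated in degrees divisible by $2p-2$. Call an $\mathbb E_m$-map $T\to S$ to an $\mathbb E_\infty$-ring *rationally commutative* if $T_{\mathbb Q}\to S_{\mathbb Q}$ refines to an $\mathbb E_\infty$-map, for some $\mathbb E_\infty$-refinement of $T_{\mathbb Q}$.

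**Theorem 1.3.** *Let $p\ge5$. Let $R$ be a sparse $\mathbb E_\infty$-ring whose homotopy is a polynomial $\mathbb Z_{(p)}$-algebra on generators of positive degree, finitely many in each degree. Let $D_*$ be the quotient of $\pi_*R$ by some of these generators. Suppose there is a rationally commutative $\mathbb E_{2p-2}$-map from $R$ to a sparse $\mathbb E_\infty$-ring $S$ which induces an injection $D_*\to\pi_*S$ with torsion-free cokernel. Then $D_*$ is the homotopy of an $\mathbb E_{p-1}$-$R$-algebra.*

The strategy resembles the one Burklund introduced for Moore spectra [Bur22]. He builds a quotient out of $\mathbb E_n$-cells, which are read off from an $n$-fold bar construction. He then avoids computing the obstructions by moving to another monoidal category, where the groups containing them vanish. His category comes from an Adams resolution, and the price is that one must divide by a power of the given map.

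We cannot replace the kernel of $\mathrm{MU}_*\to\mathrm{BP}_*$ by a power, so we pay in commutativity instead. Our category consists of modules over the last term of a tower of Thom spectra
$$R=T_0\to T_1\to\cdots\to T_e$$
modelled on a Tate resolution [Tat57] of $D_*$. Each step costs one level of commutativity and keeps one more iterated bar construction free. The two counts meet near $p$, and there the obstruction groups are zero.

We set up the obstruction theory in Section 2, build the tower in Section 3 and prove the vanishing statement in Section 4. The theorems are deduced in Section 5. Appendix A constructs the map $\mathrm{MU}\to S$ needed for $\mathrm{BP}$.

Several other ingredients have precedents. The cellular approach to $\mathrm{BP}$ goes back to Priddy [Pri80], and the use of its iterated bar constructions to [BM13]. Quotients were realized as Thom spectra in [BSS20, HW18]. The way we use torsion-freeness and polynomial Hopf algebras is adapted from Wilson [Wil73, Wil75], whose spaces were applied to structured ring spectra in [HY20, HRW22].

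We do not claim that the bounds are sharp. Theorem 1.2 has the right order of growth. For $\mathrm{BP}$ alone we obtain $p+1\le\mathrm{coh}_{\mathrm{BP}}(p)\le2p^2+3$, and we do not determine the order of growth.

### Conventions

1. We fix $p\ge5$, put $q=2p-2$ and $\mathbb F=\mathbb F_p$, and localize everything at $p$. Homology has coefficients in $\mathbb F$ unless others are indicated.
2. A ring spectrum is *connected* if it is connective, has finitely generated homotopy groups, and has $\pi_0=\mathbb Z_{(p)}$. For $\mathbb F$-algebras we ask instead that $\pi_0=\mathbb F$. Connected rings have a unique augmentation to $\mathbb F$.
3. We write $\underline F_i=\Omega^\infty\Sigma^iF$ and $R[Y]=R\otimes\Sigma^\infty_+Y$.
4. A graded set has *type $t$* if it is finite in each degree and lies in positive degrees congruent to $t$ modulo $q$. We write $\Phi(U)$ for the free graded-commutative algebra on $U$, over $\mathbb Z_{(p)}$ or $\mathbb F$ according to context. It is *free of type $t$* if $U$ has type $t$.
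5. A map of graded groups is *$d$-connected* if it is bijective below degree $d$ and surjective in degree $d$. Tor groups are graded by total degree.
6. We write $\mathrm{Bar}\,H=\mathbb F\otimes_H\mathbb F$. This functor takes augmented $\mathbb E_m$-algebras to augmented $\mathbb E_{m-1}$-algebras, is symmetric monoidal, and preserves geometric realizations.

## 2. An obstruction theory for images

Fix $n\ge2$, a connected $\mathbb E_{n+1}$-ring $T$, and an $\mathbb E_{n+1}$-map from $T$ to a sparse ring $S$. Let $D_*$ be the image of $\pi_*T\to\pi_*S$.

**Example 2.1.** One can try to realize $D_*$ by attaching $\mathbb E_n$-$T$-algebra cells to kill the kernel of the map to $S$, one degree at a time. A cell attached along a torsion class creates a new class of infinite order. If the dimension of the cell is divisible by $q$, this class may map to an element of $\pi_*S$ outside $D_*$. No later cell can remove it.

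We will show that, under a rational hypothesis, cells of these dimensions are the only problem. For a connected $\mathbb E_n$-$T$-algebra $A$, define $L(A)$ by
$$\mathrm{Bar}^n(\mathbb F\otimes_TA)\simeq\mathbb F\oplus\Sigma^nL(A).$$

**Recollection 2.2.** The module $L(A)$ is the $\mathbb E_n$-indecomposables of $\mathbb F\otimes_TA$; see [BM11] or [HA, §5.2.3]. We use two of its properties.

1. Attaching an $\mathbb E_n$-cell of dimension $k$ to $A$ attaches one copy of $\Sigma^k\mathbb F$ to $L(A)$.
2. If the cofiber of $A\to A'$ is $(k+1)$-connective, with $k\ge1$, then so is the cofiber of $L(A)\to L(A')$. The bottom homotopy group of the latter is naturally $\pi_{k+1}(A'/A)\otimes\mathbb F$.

The second follows by applying the bar filtration $n$ times.

**Definition 2.3.** A *$k$-stage* is an $\mathbb E_n$-$T$-algebra $A$ whose unit induces the quotient map $\pi_*T\to D_*/D_{>k}$ on homotopy.

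**Proposition 2.4.** *Suppose that*

1. *$\pi_*S/D_*$ is torsion-free;*
2. *$T\to S_{\mathbb Q}$ factors through an $\mathbb E_{n+1}$-ring $D_{\mathbb Q}$ whose homotopy maps isomorphically onto $D_*\otimes\mathbb Q$;*
3. *$\pi_{k+1}L(A)=0$ for every $k$-stage $A$ with $q\mid k+1$.*

*Then there is an $\mathbb E_n$-$T$-algebra whose unit induces $\pi_*T\to D_*$.*

*Proof.* First let $A\to S$ be a map of $\mathbb E_n$-$T$-algebras, where $A$ is built from cells of dimensions not divisible by $q$. The obstruction to lifting $A\to S_{\mathbb Q}$ to $D_{\mathbb Q}$ over a $k$-cell lies in $\pi_k(S_{\mathbb Q}/D_{\mathbb Q})=0$. So the image of $\pi_*A$ lies rationally in $D_*\otimes\mathbb Q$. By (1), this image is exactly $D_*$.

We now construct connected algebras $T=A_0\to A_1\to\cdots$ over $S$ such that:

- $A_k$ has finitely many cells, of dimensions at most $k+1$ and not divisible by $q$;
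- $\tau_{\le k}A_k$ is a $k$-stage;
- $\pi_{k+1}L(A_k)\to\pi_{k+1}L(\tau_{\le k}A_k)$ is injective.

Given $A_{k-1}$, the first paragraph gives a surjection $\pi_kA_{k-1}\to D_k$. Let $N$ be its kernel. Form $A_k$ by attaching $(k+1)$-cells along a minimal generating set of $N$. The map to $S$ extends, and $\tau_{\le k}A_k$ is a $k$-stage. By Recollection 2.2 there is an exact sequence
$$0\to\pi_{k+1}L(\tau_{\le k}A_k)\to N/p\to\pi_kL(A_{k-1})\to\pi_kL(\tau_{\le k}A_k).$$
The last map is injective, since its composite to $\pi_kL(\tau_{\le k-1}A_{k-1})$ is injective. Hence
$$N/p\cong\pi_{k+1}L(\tau_{\le k}A_k).$$
If $q\mid k+1$, then (3) and Nakayama's lemma give $N=0$, so no cells were attached. Finally, by minimality $\pi_{k+1}L(A_k)$ injects into $\pi_{k+1}(L(A_k)/L(A_{k-1}))\cong N/p$. This gives the third property.

The colimit of the $A_k$ is the required algebra. $\square$

## 3. Changing the base

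Let $R\to S$ and $D_*$ be as in Theorem 1.3. We identify $D_*$ with the subring of $\pi_*R$ on the surviving generators. In this section we construct the rings over which Proposition 2.4(3) will hold.

**Recollection 3.1.** For $i>0$, the ring $H_*(\underline{\mathrm{BP}}_i;\mathbb Z_{(p)})$ is torsion-free. It is polynomial for $i$ even and exterior for $i$ odd [Wil73, Theorem 3.3]. Comparison with rational homotopy shows that it is free of type $i$.

**Recollection 3.2.** We use two facts about free algebras.

1. Let $U$ have type $t$. The Tor algebra of $\Phi(U)$, with both coefficients the ground ring, is exterior on the suspensions $\sigma U$ for $t$ even. It is a divided power algebra on $\sigma U$ for $t$ odd. In both cases it has the Poincaré series of $\Phi(\sigma U)$. A multiplicative bar spectral sequence with this $E^2$-page, possibly tensored with an even ring in filtration zero, collapses. Indeed, the page is either generated in filtration at most one or concentrated in even degrees.
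2. Let $Y$ be a connected infinite loop space with $H_*Y$ free of type $t$. A subalgebra of $H_*Y$ which is a one-sided coideal is a Hopf subalgebra, by cocommutativity. It is reduced if $t$ is even, and has only odd primitives if $t$ is odd. By the structure theorems of [MM65] it is therefore free on generators of the parity of $t$. Its Poincaré series determines their degrees.

**Lemma 3.3.** *Let $Z$ be a simply connected space with torsion-free homotopy groups, such that each $\pi_{qi}Z$ is finitely generated and $Z_{\mathbb Q}$ is an infinite loop space. Let $F$ be a sum of copies of $\Sigma^{q(i-1)}\mathrm{BP}$, one for each element of a basis of $\pi_{qi}Z$, for all $i\ge1$. Then there is a pointed map*
$$X=\underline F_q\longrightarrow Z$$
*which is surjective on every $\pi_{qi}$. Its rationalization is an infinite loop map for some infinite loop structure on $X_{\mathbb Q}$.*

*Proof.* We lift through the Postnikov tower of $Z$. The $k$-invariants vanish rationally. The groups $H^*(X;\pi_sZ)$ are torsion-free by Recollection 3.1, so every obstruction is zero. A lift to $\tau_{\le s}Z$ can be altered by any class in $H^s(X;\pi_sZ)$. The maps $\mathrm{BP}\to\mathbb Z_{(p)}$ provide classes dual to the bottom spheres of the factors of $X$. We can therefore send these spheres to the chosen basis elements.

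Split $Z_{\mathbb Q}=Z'\times Z''$ as an infinite loop space, where $Z'$ carries the homotopy in degrees divisible by $q$. The map $X_{\mathbb Q}\to Z''$ is null because $H^*(X;\mathbb Q)$ is sparse. The map $X_{\mathbb Q}\to Z'$ is surjective on homotopy, and both spaces are products of rational Eilenberg–Mac Lane spaces. It can therefore be completed to an equivalence $X_{\mathbb Q}\simeq Z'\times X'$, with $X'$ another such product. Transport the infinite loop structure along this equivalence. $\square$

**Proposition 3.4.** *There is a sequence $R=T_0\to T_1\to\cdots\to T_{p-2}$ of connected rings over $S$ with the following properties.*

1. *$T_j$ is an $\mathbb E_{q-j}$-$R$-algebra, and $T_j\to S$ is a rationally commutative $\mathbb E_{q-j}$-map.*
2. *$\pi_*T_j=D_*\otimes\Phi(V_j)$, where $V_j$ has type $j$ and maps to zero in $\pi_*S$.*
3. *$T_{j+1}=T_j\otimes_{R[\Omega Y_{j+1}]}R$, where $Y_{j+1}=\underline F_{j+1}$ is simply connected and $F$ is a finite type sum of spectra $\Sigma^{qi}\mathrm{BP}$ with $i\ge0$.*
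4. *$\pi_*R[\Omega Y_{j+1}]=\pi_*R\otimes\Phi(U)\otimes\Phi(U')$, for sets $U,U'$ of type $j$ in the augmentation ideal. The set $U'$ maps to zero in $\pi_*T_j$. The set $U$ maps to zero in $\pi_*S$, and $D_*\otimes\Phi(U)\to\pi_*T_j$ is an isomorphism.*

*Proof.* Suppose $T_j$ has been constructed, with $j<p-2$. Put $m=q-j$, let $K=(V_j)$ be the kernel of $\pi_*T_j\to\pi_*S$, and set
$$Z=\operatorname{fib}(B^mSL_1T_j\to B^mSL_1S).$$
This space is $m$-connected, and for $i\ge0$ there are exact sequences
$$0\to\pi_{i+1}S/D_{i+1}\to\pi_{m+i}Z\to K_i\to0.$$
So $\pi_*Z$ is torsion-free, and $\pi_{m+i}Z=K_i$ when $q\mid m+i$. By (1), $Z_{\mathbb Q}$ is an infinite loop space.

Choose $X=\underline F_q\to Z$ as in Lemma 3.3, and put $Y=Y_{j+1}=\Omega^{m-1}X$. Looping $m$ times gives a commutative square of $\mathbb E_m$-rings
$$\begin{array}{ccc}\mathbb S[\Omega Y]&\longrightarrow&\mathbb S\\ \downarrow&&\downarrow\\ T_j&\longrightarrow&S.\end{array}$$
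Define
$$T_{j+1}=T_j\otimes_{\mathbb S[\Omega Y]}\mathbb S=T_j\otimes_{R[\Omega Y]}R.$$
This is the Thom spectrum of an $\mathbb E_{m-1}$-map $Y\to BSL_1T_j$, so it is an $\mathbb E_{m-1}$-$T_j$-algebra [AB19]. The square gives it a map to $S$. By the last part of Lemma 3.3, the rationalized square refines to one of $\mathbb E_\infty$-rings. This proves (1) and (3).

The Atiyah–Hirzebruch spectral sequence for $\pi_*R[\Omega Y]$ is torsion-free, so it collapses. Hence $\pi_*R[\Omega Y]$ is free over $\pi_*R$ on a set of type $j$, which we choose in the augmentation ideal. The square shows that these generators map into $K$. They generate $K$ as an ideal, because each element of $V_j$ comes from $\pi_*\Omega Y$.

Let $U$ be a subset of the generators which maps to a $D_*$-basis of $K/K^2$. Then $D_*\otimes\Phi(U)\to\pi_*T_j$ is surjective, and it is bijective by a count of ranks. From each remaining generator subtract the element of $D_*\otimes\Phi(U)$ with the same image. The resulting set $U'$ satisfies (4).

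By (4), the Künneth spectral sequence for $\pi_*T_{j+1}$ has
$$E^2=D_*\otimes\operatorname{Tor}^{\Phi(U')}(\mathbb Z_{(p)},\mathbb Z_{(p)}).$$
It collapses, so $\pi_*T_{j+1}$ is a free $D_*$-module. The augmentation $T_j\to\mathbb F$ induces $T_{j+1}\to\mathbb F[Y]$, and hence a ring map
$$\pi_*T_{j+1}\otimes_{D_*}\mathbb F\longrightarrow H_*Y.$$
This map is injective, since its associated graded is the inclusion
$$\operatorname{Tor}^{\Phi(U')}(\mathbb F,\mathbb F)\subset\operatorname{Tor}^{\Phi(U)\otimes\Phi(U')}(\mathbb F,\mathbb F).$$
The Thom diagonal $T_{j+1}\to T_{j+1}\otimes_RR[Y]$ covers the diagonal of $\mathbb F[Y]$, and $R[Y]$ is a free $R$-module. So the image is a one-sided coideal. By Recollection 3.2 it is free of type $j+1$.

Let $V_{j+1}\subset\pi_*T_{j+1}$ lift a set of free generators. Then $\pi_*T_{j+1}=D_*\otimes\Phi(V_{j+1})$. Since $q\nmid j+1$ and $S$ is sparse, $V_{j+1}$ maps to zero in $\pi_*S$. This proves (2). $\square$

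## 4. Vanishing of the obstruction groups

The bar construction takes a polynomial algebra to an exterior algebra. It takes an exterior algebra to one which may have relations, and these cause the obstructions. We show that each step of the tower postpones the first relation by one bar construction.

**Definition 4.1.** A connected $\mathbb E_2$-$\mathbb F$-algebra $H$ is *free of type $t$ through degree $d$* if there is a $d$-connected ring map $\Phi(U)\to\pi_*H$ with $U$ of type $t$.

In this case the bar complex shows that
$$\operatorname{Tor}^{\Phi(U)}(\mathbb F,\mathbb F)\to\operatorname{Tor}^{\pi_*H}(\mathbb F,\mathbb F)\quad\text{is $(d+1)$-connected.}\tag{$*$}$$
The same holds for any $d$-connected map of connected graded algebras.

**Lemma 4.2.** *Let $H$ be free of even type $t$ through degree $d$.*

1. *If $H$ is an $\mathbb E_3$-algebra, then $\mathrm{Bar}\,H$ is free of type $t+1$ through degree $d+1$.*
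2. *If $q\mid t+2$, then $\pi_*\mathrm{Bar}^2H$ is sparse in degrees at most $d+2$.*

*Proof.* The bar spectral sequence of $H$ is multiplicative. By $(*)$, in degrees at most $d+1$ it is generated by classes of filtration one, which are permanent cycles. So $\Phi(\sigma U)\to E^\infty$ is $(d+1)$-connected.

In (1), the ring $\pi_*\mathrm{Bar}\,H$ is graded-commutative. This map therefore lifts to a $(d+1)$-connected ring map into it.

In (2), Tor over the filtered algebra $\pi_*\mathrm{Bar}\,H$ is bounded in each degree by Tor over $E^\infty$. In degrees at most $d+2$, the latter is a quotient of the divided power algebra on $\sigma^2U$, which is sparse. $\square$

**Lemma 4.3.** *Let $Y$ be a connected infinite loop space with $H_*Y$ free of type $t$ and $H_*BY$ free of type $t+1$. Put $G=\mathbb F[Y]$. Let $H$ be a left $G$-module in connected $\mathbb E_2$-$\mathbb F$-algebras. Suppose that $H$ is free of type $t$ through degree $d$, and that $\pi_*G\to\pi_*H$ is onto in degrees at most $d$. Then:*

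1. *$\pi_*\mathrm{Bar}\,G\to\pi_*\mathrm{Bar}\,H$ is onto in degrees at most $d+1$;*
2. *$\mathbb F\otimes_GH$ is free of type $t+1$ through degree $d$.*

*Proof.* Write $\overline H=\pi_*H/\pi_{>d}H$. Choose free generators $U\sqcup U'$ of $\pi_*G$ so that $U$ maps to a minimal generating set of $\overline H$ and $U'$ maps to zero there. Then $\Phi(U)\to\pi_*H$ is $d$-connected. The bar spectral sequence of $G$ collapses, so (1) follows from $(*)$.

For (2), consider the maps
$$\operatorname{Tor}^{\Phi(U')}(\mathbb F,\mathbb F)=\operatorname{Tor}^{\pi_*G}(\mathbb F,\Phi(U))\to\operatorname{Tor}^{\pi_*G}(\mathbb F,\overline H)\to\operatorname{Tor}^{\pi_*G}(\mathbb F,\mathbb F).$$
The first is onto in degrees at most $d$, and the composite is injective. In these degrees the middle term is the $E^2$-page for $\mathbb F\otimes_GH$. That page therefore agrees with the left term and injects into the collapsing spectral sequence for $\mathbb F[BY]$. It follows that no differential hits a class of degree at most $d$, and that
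$$\pi_*(\mathbb F\otimes_GH)\to H_*BY$$
is injective in these degrees.

The image is a subalgebra. It is also a one-sided coideal, because $\mathbb F\otimes_GH$ is a colimit over $BY$ and so carries a natural coaction of $\mathbb F[BY]$. By Recollection 3.2 the image is free. Through degree $d$ it has the Poincaré series of $\Phi(\sigma U')$, so its generators in this range have type $t+1$. $\square$

Fix $k\ge0$ and $n$. For $0\le c\le n-2$, call a connected $\mathbb E_n$-$\mathbb F$-algebra $H$ *$(t,c)$-free* if $\mathrm{Bar}^iH$ is free of type $t+i$ through degree $k+1+i$ for all $0\le i\le c$.

**Corollary 4.4.** *Let $H$ be $(t,c)$-free.*

1. *If $t+c$ is even and $c\le n-3$, then $H$ is $(t,c+1)$-free.*
2. *Let $Y$ be a connected infinite loop space with $H_*B^iY$ free of type $t+i$ for $0\le i\le c+1$. Suppose $H$ is an $\mathbb E_n$-$\mathbb F[Y]$-algebra whose unit is onto on homotopy in degrees at most $k+1$. Then $\mathbb F\otimes_{\mathbb F[Y]}H$ is $(t+1,c)$-free.*

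*Proof.* Part (1) is Lemma 4.2(1). In (2), $H$ is a left $\mathbb F[Y]$-module in $\mathbb E_n$-algebras. By Convention 6 there are equivalences of $\mathbb E_{n-i}$-algebras
$$\mathrm{Bar}^i(\mathbb F\otimes_{\mathbb F[Y]}H)\simeq\mathbb F\otimes_{\mathbb F[B^iY]}\mathrm{Bar}^iH.$$
Lemma 4.3(1) shows, by induction on $i$, that $H_*B^iY\to\pi_*\mathrm{Bar}^iH$ is onto in degrees at most $k+1+i$. Now apply Lemma 4.3(2) for each $i\le c$. $\square$

We apply this to the tower. Choose $r\in\{0,1,2\}$ and put
$$n=p-1+r,\qquad e=p-2-r.$$
Then $e\ge1$ and $n+1=q-e$, so $T_e$ is an $\mathbb E_{n+1}$-ring. For a $k$-stage $A$ over $T=T_e$, write $H_j=\mathbb F\otimes_{T_j}A$.

Proposition 3.4(3) gives $\mathbb F\otimes_{T_j}T_{j+1}\simeq\mathbb F[Y_{j+1}]$ as $\mathbb E_{n+1}$-algebras for $j<e$. Thus $H_j$ is an $\mathbb E_n$-$\mathbb F[Y_{j+1}]$-algebra, and
$$H_{j+1}\simeq\mathbb F\otimes_{\mathbb F[Y_{j+1}]}H_j.$$

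**Lemma 4.5.** *For $j<e$, the unit $H_*Y_{j+1}\to\pi_*H_j$ is onto in degrees at most $k+1$. Moreover, $H_0$ is $(1,0)$-free.*

*Proof.* The unit is the map $\mathbb F\otimes_{R[\Omega Y_{j+1}]}R\to\mathbb F\otimes_{T_j}A$. In the notation of Proposition 3.4(4), the map of Künneth $E^2$-pages factors as
$$\operatorname{Tor}^{\Phi(U)\otimes\Phi(U')}(\mathbb F,\mathbb F)\to\operatorname{Tor}^{\Phi(U)}(\mathbb F,\mathbb F)=\operatorname{Tor}^{\pi_*T_j}(\mathbb F,D_*)\to\operatorname{Tor}^{\pi_*T_j}(\mathbb F,D_*/D_{>k}).$$
The first map is onto, the second is $(k+1)$-connected, and the source spectral sequence collapses. This proves surjectivity. It also shows that the target has $E^2=E^\infty$ in degrees at most $k$. For $j=0$, the restriction of the unit to the exterior subalgebra $\Phi(\sigma U)$ is therefore $(k+1)$-connected. $\square$

**Proposition 4.6.** *If $H_0$ is $(1,2r)$-free and $q\mid k+1$, then $\pi_{k+1}L(A)=0$.*

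*Proof.* By Lemma 4.5 and Corollary 4.4(2), $H_1$ is $(2,2r)$-free. Alternating the two parts of Corollary 4.4, we find that $H_j$ is $(j+1,2r+j-1)$-free for $1\le j\le e$.

We have $2r+e-1=n-2$ and $(e+1)+(n-2)=q-2$. So $\mathrm{Bar}^{n-2}H_e$ is free of type $q-2$ through degree $k+n-1$. By Lemma 4.2(2), $\pi_*\mathrm{Bar}^nH_e$ is sparse in degrees at most $k+n+1$. Since $q\nmid n$, we conclude that
$$\pi_{k+1}L(A)=\pi_{k+1+n}\mathrm{Bar}^nH_e=0.\qquad\square$$

## 5. $\mathbb E_n$-algebra Brown–Peterson spectra

**Theorem 5.1.** *In the situation of Theorem 1.3, choose $r$, $n$ and $e$ as in Section 4. Suppose that $\mathbb F\otimes_RA$ is $(1,2r)$-free for every $k$ and every $k$-stage $A$ over $T_e$. Then $D_*$ is the homotopy of an $\mathbb E_{p-1+r}$-$R$-algebra.*

*Proof.* We check the hypotheses of Proposition 2.4 for $T_e\to S$. The first is assumed, and the third is Proposition 4.6.

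For the second, $(T_e)_{\mathbb Q}\to S_{\mathbb Q}$ refines to an $\mathbb E_\infty$-map. Its source has free homotopy, so it is the free rational $\mathbb E_\infty$-ring on $V_e$ and the generators of $D_*$. The map kills $V_e$. It therefore factors through the free rational $\mathbb E_\infty$-ring on the generators of $D_*$.

We obtain an $\mathbb E_n$-$T_e$-algebra with homotopy $D_*$, and we restrict it along $R\to T_e$. $\square$

*Proof of Theorem 1.3.* Take $r=0$ and use Lemma 4.5. $\square$

For $\mathrm{BP}$ we can take $r>0$, because $R$ will itself be a Thom spectrum. Let $\ell=\mathrm{BP}\langle1\rangle$ be the Adams summand, so that $bu=\bigoplus_{i=1}^{p-1}\Sigma^{2i}\ell$. Consider the infinite loop maps
$$W_2=\underline{\mathrm{BP}}_q\longrightarrow W_1=\underline\ell_q\longrightarrow BU$$
and their Thom spectra $R_2\to R_1\to\mathrm{MU}$. The ring $H_*B^iW_2$ is free of type $i$ for all $i\ge0$. The same is true of $H_*B^iW_1$ for $i\le2$, since these spaces are factors of $BU$, $SU$ and $BSU$.

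**Lemma 5.2.** *For $r=1,2$, the composite $R_r\to\mathrm{MU}\to\mathrm{BP}$ has a section as a map of homotopy ring spectra. The hypotheses of Theorem 1.3 hold with $R=R_r$ and $D_*=\mathrm{BP}_*$.*

*Proof.* The map $H_*R_1\to H_*\mathrm{MU}$ is bijective on indecomposables in degrees divisible by $q$. The map $W_2\to W_1$ has a section by Wilson's splitting theorem [Wil75]. So in both cases $H_*R_r$ is a sparse polynomial algebra which surjects onto $H_*\mathrm{BP}$.

By the Milnor–Moore theorem, $H^*R_r$ is a sum of even shifts of $H^*\mathrm{BP}$. The Adams spectral sequence then shows that $R_r$ has even homotopy. A $p$-typical orientation gives a ring map $\mathrm{BP}\to R_r$. Its composite to $\mathrm{BP}$ is unital, hence an automorphism, and we normalize it to be the identity.

Now $H_*R_r=H_*\mathrm{BP}\otimes C$, where $C$ is the algebra of comodule primitives. This $C$ is the quotient of $H_*R_r$ by part of a set of generators, so it is polynomial. The Adams spectral sequence gives $\pi_*R_r=\mathrm{BP}_*\otimes\Phi(V_0)$ with $V_0$ of type $0$. After subtracting elements of $\mathrm{BP}_*$, we may assume that $V_0$ maps to zero in $\mathrm{BP}_*$. The map to $S$ is supplied by Proposition A.1. $\square$

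**Lemma 5.3.** *Let $r\in\{1,2\}$ and $R=R_r$. For every $k$-stage $A$ over $T_e$, the algebra $\mathbb F\otimes_RA$ is $(1,2r)$-free.*

*Proof.* Put $H=\mathbb F\otimes A$. It is an $\mathbb E_n$-algebra over $\mathbb F\otimes R\simeq\mathbb F[W_r]$, and $\mathbb F\otimes_RA=\mathbb F\otimes_{\mathbb F[W_r]}H$. The composite $\mathrm{BP}\to R\to A$ induces a $(k+1)$-connected map
$$H_*\mathrm{BP}=\mathbb F[\zeta_1,\zeta_2,\dots]\to\pi_*H.$$
So $H$ is $(0,0)$-free, and $H_*W_r\to\pi_*H$ is onto in degrees at most $k+1$.

It suffices to prove that $H$ is $(0,2r-2)$-free. Indeed, Corollary 4.4 then shows in turn that $H$ is $(0,2r-1)$-free, that $\mathbb F\otimes_RA$ is $(1,2r-1)$-free, and that $\mathbb F\otimes_RA$ is $(1,2r)$-free. This settles $r=1$.

For $r=2$ we use Dyer–Lashof operations as in [BM13]. By Lemma 4.2, $\mathrm{Bar}\,H$ is exterior on the classes $\sigma\zeta_s$ through degree $k+2$. By Lemma 4.3(1), the commutative Hopf algebra $\pi_*\mathrm{Bar}^2H$ is a quotient of $H_*B^2W_2$ in degrees at most $k+3$. Its generators in this range thus have type $2$. By Borel's structure theorem, it remains to exclude a nonzero class $y$ with $y^p=0$ and $p|y|\le k+2$.

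Such a class of least degree is primitive. In degrees at most $k+2$, the associated graded coalgebra for the bar filtration is the divided power coalgebra on the $\sigma^2\zeta_s$. Hence $y$ is a multiple of some $\sigma^2\zeta_s$, of degree $2p^s$.

Lift $\zeta_s$ to $x\in H_*R=H_*W_2$. In $H_*B^2W_2$ we have $(\sigma^2x)^p=\sigma^2Q^{p^s}x$. The map from $H_*R$ to the dual Steenrod algebra preserves Dyer–Lashof operations, and there $Q^{p^s}\zeta_s=\pm\zeta_{s+1}$ [BMMS86, III.2.3]. This map factors through $\pi_*H$, which injects into the dual Steenrod algebra in degrees at most $k$. Since $|\zeta_{s+1}|\le k$, we get
$$(\sigma^2\zeta_s)^p=\pm\sigma^2\zeta_{s+1}\ne0,$$
a contradiction. $\square$

*Proof of Theorem 1.1.* Theorem 5.1 with $r=2$ gives an $\mathbb E_{p+1}$-$R_2$-algebra $A$ with homotopy $\mathrm{BP}_*$. The composite $\mathrm{BP}\to R_2\to A$ is an equivalence of homotopy ring spectra. $\square$

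*Proof of Theorem 1.2.* In the same way, $r=1$ makes $\mathrm{BP}$ an $\mathbb E_p$-$R_1$-algebra.

The stable Adams conjecture, proved in [BK22, Fri26], says that $J\psi^g\simeq J$ as maps of spectra $bu\to\Sigma\,sl_1\mathbb S$, for any prime $g\ne p$. Choose $g$ to generate $\mathbb F^\times$. Then $\psi^g-1$ is invertible on $\Sigma^{2i}\ell$ for $0<i<p-1$, so $J$ is null on these summands. Let $W'$ be the infinite loop space of their sum. We get $\mathrm{MU}\simeq R_1[W']$, and hence an $\mathbb E_\infty$-retraction $\mathrm{MU}\to R_1$. Restrict the algebra structure along it.

The resulting unit agrees with Quillen's map on $\pi_*R_1$. Rationally, $\mathrm{MU}_*$ is generated over $\pi_*R_1$ in degrees not divisible by $q$, where both maps vanish. The two orientations therefore have the same formal group law. Since $\mathrm{BP}_*$ is torsion-free, they are equal. $\square$

## Appendix A. A generic $p$-typical orientation of height one

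This appendix proves the remaining input.

**Proposition A.1.** *There is a sparse $\mathbb E_\infty$-ring $S$ with a rationally commutative $\mathbb E_q$-map $\mathrm{MU}\to S$ whose effect on homotopy is Quillen's map followed by an injection $\mathrm{BP}_*\to\pi_*S$ with torsion-free cokernel.*

We describe $\mathbb E_n$-orientations as in [CM15], and linearize the problem with Rezk's logarithm as in [AHR10]. Upper bounds on the coherence of $p$-typical orientations are given in [JN10, CL25, Suk26].

### A.1. The coordinate

Let $\kappa$ be an algebraic closure of $\mathbb F(t_2,t_3,\dots)$. Let $\mathbb W$ be its ring of Witt vectors, with Frobenius $\varphi$. Extend $\varphi$ to power series by $\varphi(x)=x^p$. For $a\in1+p\mathbb W$ put
$$u=ax+\sum_{k\ge1}p^{k(p-1)-1}x^{p^k},\qquad z=\sum_{i\ge0}\frac{\varphi^i(u)}{p^i},\qquad y=\exp z.$$
Thus $y$ is the Artin–Hasse–Shafarevich exponential of $u$. It satisfies $\varphi(y)=y^pe^{-pu}$, so $y\in1+ax+x^2\mathbb W[[x]]$ by Dwork's lemma.

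Regard $y$ as the standard function on $\widehat{\mathbb G}_m$. Then $x$ is a coordinate on this formal group. It is $p$-typical, because $z$ involves only the powers $x^{p^i}$.

**Lemma A.2.** *One can choose $a$ so that the formal group law of $x$ has $v_1\equiv1$ and $v_i\equiv t_i$ modulo $p$ for $i\ge2$.*

*Proof.* The $p$-typical law over $\kappa$ with these values has height one. By Lazard's theorem it is isomorphic to $\widehat{\mathbb G}_m$. Since $v_1=1$, the derivative of the isomorphism lies in $\mathbb F^\times$, and we can make it $1$. The isomorphism is then a $p$-typical curve $\overline y=1+x+\cdots$ in $\widehat{\mathbb G}_m$.

The group of $p$-typical curves consists of the products $\prod_i\mathrm{AH}(a_ix^{p^i})$, where $\mathrm{AH}$ is the Artin–Hasse series. If $a=\sum p^i[c_i]$, then the term $ax$ of $u$ contributes the factor $\prod_i\mathrm{AH}(c_i^{p^i}x^{p^i})$ to $y$ modulo $p$. The other terms contribute a fixed $p$-typical curve with no linear term. Since $\kappa$ is perfect, we can choose the $c_i$, with $c_0=1$, so that $y\equiv\overline y$. $\square$

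Fix such an $a$. Let $\mathcal O$ be the $p$-completion of $\mathbb W((x))=\mathbb W((y-1))$. Let $\psi$ be the Frobenius lift on $\mathcal O$ with $\psi(y)=y^p$. Put
$$\partial=y\frac{d}{dy},\qquad\delta=x\frac{d}{dx},\qquad w=\delta z=\sum_{i\ge0}\varphi^i(\delta u).$$
Then $\partial\psi=p\psi\partial$, $\partial=w^{-1}\delta$ and $\varphi(w)=w-\delta u$. Modulo $p$ we have $u\equiv x$ and $w\equiv\overline w:=\sum_{i\ge0}x^{p^i}$.

### A.2. Repeated integration

**Lemma A.3.** *The element $(1-\psi)(\partial x/x)$ lies in $\partial^p\mathcal O$.*

*Proof.* Note that $\partial x/x=w^{-1}$. It suffices to find $\Xi\in\mathcal O[t]/t^p$ with
$$(\partial+t)\,\Xi=(1-\psi)(w^{-1}),$$
for then the right side is $\partial^p$ of the coefficient of $t^{p-1}$ in $\Xi$. We solve this equation with $p$ inverted, in two pieces, and compare the denominators.

*Step 1: changing the Frobenius lift.* We use the usual Taylor homotopy. For a parameter $s$, set
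$$\psi_s(h)=\sum_{j\ge0}\frac{(-psu)^j}{j!}\psi(\partial^jh).$$
This is a ring map with $\psi_s(y)=y^pe^{-psu}$, so $\psi_0=\psi$ and $\psi_1=\varphi$. Put
$$P_s=e^{-stu}\psi_s(w^{-1}),\qquad P'_s=tP_s+p\,e^{-stu}\psi_s(\partial w^{-1}).$$
Termwise differentiation gives $\frac{d}{ds}P_s=-uP'_s$ and $(\partial+t)P_s=(1-s\,\partial u)P'_s$. Hence
$$\frac{d}{ds}\bigl((1-s\,\partial u)P_s\bigr)=-(\partial+t)(uP_s).$$
Integrate from $0$ to $1$ and use $(1-\partial u)\varphi(w^{-1})=w^{-1}$. We obtain
$$\psi(w^{-1})-e^{-tu}w^{-1}=(\partial+t)\,\Xi_1,\qquad \Xi_1=\sum_{i=0}^{p-1}\sum_{j\ge0}\frac{(-1)^{i+j}p^j\,t^iu^{i+j+1}}{i!\,j!\,(i+j+1)}\,\psi(\partial^jw^{-1}).$$

The denominator divides $(i+j+1)!$, whose valuation is at most $1+\lfloor j/(p-1)\rfloor$. So the series converges, and the terms with $j\ge1$ are integral. Among the terms with $j=0$, only $i=p-1$ fails to be integral. Since $(p-1)!\equiv-1$ and $x=\overline w-\overline w^p$, we find
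$$p\,\Xi_1\equiv-t^{p-1}(x/\overline w)^p=t^{p-1}\bigl(\overline w^{\,p(p-1)}-1\bigr)\pmod p.\tag{1}$$

*Step 2: integrating the remainder.* On series without constant term, $\delta$ is rationally invertible. The equation $(\partial+t)\Xi_2=(1-e^{-tu})w^{-1}$ is equivalent to $(\delta+tw)\Xi_2=1-e^{-tu}$. It is solved by
$$\Xi_2=\sum_{\substack{b\ge1,\ j\ge0\\ b+j\le p-1}}\frac{(-1)^{b+j-1}t^{b+j}}{b!}\,\delta^{-1}(w\delta^{-1})^j(u^b).$$

Expand each copy of $u$ and $w$ into monomials. In a given term, let $p^k$ be the least exponent chosen from a copy of $u$. Each of the $j+1$ operators $\delta^{-1}$ divides by a sum of at most $p-1$ powers of $p$. The valuation of such a sum is that of its smallest summand, which is at most $k$. So the term is integral if $k=0$.

If $k\ge1$, the numerator has valuation at least $b(k(p-1)-1)$, and the denominator has valuation at most $k(j+1)\le k(p-b)$. The term is then integral unless $b=1$, $j=p-2$, and every exponent chosen from $w$ is at least $p^k$. In that case the denominator is exactly $p$. Therefore
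$$p\,\Xi_2\equiv-t^{p-1}\sum_{k\ge1}\eta^{p^k}\pmod p,\qquad\text{where }\eta=\delta^{-1}(\overline w\delta^{-1})^{p-2}(x)\in\mathbb F[[x]].$$

To compute $\eta$, write $\overline w=x+v$ with $v=\overline w^p$, so that $\delta v=0$. Then $\eta$ is a combination of the monomials $x^iv^{p-1-i}$ with $1\le i\le p-1$. The coefficient of this monomial is $1/i!$ times the coefficient of $s^{p-1-i}$ in
$$\prod_{l=1}^{i}(1-s/l)^{-1}\equiv\prod_{l=i+1}^{p-1}(1-s/l)\pmod{s^{p-1}}.$$
It is therefore $-(-1)^i$. This gives
$$\eta=v^{p-1}-(x+v)^{p-1}=\overline w^{\,p(p-1)}-\overline w^{\,p-1}.$$
The sum over $k$ telescopes, and
$$p\,\Xi_2\equiv t^{p-1}\,\overline w^{\,p(p-1)}\pmod p.\tag{2}$$

By (1) and (2), the element $\Xi=\Xi_2-\Xi_1-t^{p-1}/p$ is integral. It solves the original equation, because $\partial+t$ kills $t^{p-1}/p$ modulo $t^p$. $\square$

**Corollary A.4.** *Let $\theta=ax/(y-1)$ and $g=\frac1p\log(\theta^p/\psi\theta)$. Then $g$ differs by a constant from $\partial^{p-1}h$ for some $h\in\mathbb W[[y-1]]$.*

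*Proof.* We have
$$\partial g=(1-\psi)\frac{\partial x}{x}-(1-\psi)\frac{y}{y-1},\qquad(1-\psi)\frac{y}{y-1}=\sum_{i=1}^{p-1}y^i\,\psi\Bigl(\frac1{y-1}\Bigr).$$
For $0<i<p$, the identity $\partial(y^i\psi f)=y^i\psi((i+p\partial)f)$ shows that $\partial$ is bijective on $y^i\psi(\mathcal O)$. This is the familiar integrality of $p$-adic polylogarithms [Col82]. Together with Lemma A.3 it gives $\partial g=\partial^ph$ for some $h\in\mathcal O$.

Discarding the negative powers of $y-1$ commutes with $\partial$ and fixes $g$. So we may take $h\in\mathbb W[[y-1]]$. $\square$

### A.3. The proof of Proposition A.1

Let $E$ be the Lubin–Tate theory of $\widehat{\mathbb G}_m$ over $\kappa$ [Lur18]. It is an $\mathbb E_\infty$-$KU$-algebra with
$$\pi_*E=\mathbb W[\beta^{\pm1}],\qquad E^0(\mathbb{CP}^\infty)=\mathbb W[[y-1]],$$
where $y$ is the universal line bundle. The group $\mu_{p-1}$ acts by Adams operations. Put $S=E^{h\mu_{p-1}}$, so that $\pi_*S=\mathbb W[\beta^{\pm(p-1)}]$. Averaging gives retractions of spectra $E\to S$ and $sl_1E\to sl_1S$, both denoted $\rho$.

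Rezk's logarithm is a map of spectra $\lambda:gl_1E\to E$, natural in the ring. On units it is given by $f\mapsto\frac1p\log(f^p/\psi f)$ [Rez06, Theorem 1.9]. In particular $\lambda(\theta)=g$. On $\pi_{2i}$ it acts by $1-p^{i-1}\varphi$, which is invertible for $i\ge2$. It therefore induces an equivalence $sl_1S\simeq\tau_{\ge1}S$, compatible with $\rho$.

For $f\in\mathbb W[[y-1]]$, there is a unique homotopy class of $H$-maps $\alpha_f:BU\to\Omega^\infty E$ which restricts to $f(y)-f(1)$ on $\mathbb{CP}^\infty$. If $1+\epsilon$ is the Hopf bundle on $S^2$, so that $\epsilon^2=0$, then
$$\alpha_f\bigl((y-1)\epsilon\bigr)=f\bigl(y(1+\epsilon)\bigr)-f(y)-f(1+\epsilon)+f(1)=\epsilon\bigl(\partial f(y)-\partial f(1)\bigr).$$
Under Bott periodicity, $\Omega^2\alpha_f$ thus restricts to $\alpha_{\partial f}$ on the identity component.

With $h$ as in Corollary A.4, consider the $H$-map
$$B^qBU\to BU\xrightarrow{\ \alpha_h\ }\Omega^\infty E\simeq\Omega^\infty\Sigma^qE\xrightarrow{\ \rho\ }\Omega^\infty\Sigma^qS,$$
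where the first map is the connective cover. It lifts to an $H$-map into $\Omega^\infty\Sigma^q\tau_{\ge1}S\simeq B^qSL_1S$. Looping $q=2(p-1)$ times gives an $\mathbb E_q$-map
$$\gamma:BU\to SL_1S.$$
The restriction of $\gamma$ to $\mathbb{CP}^\infty$ has logarithm $\rho(g)$, so it equals $\rho(\theta)$. Moreover $\gamma$ is rationally $\mathbb E_\infty$, because an $H$-map between connected rational infinite loop spaces is an infinite loop map.

The Todd orientation $\mathrm{MU}\to KU\to E$, with Euler class $\beta^{-1}(y-1)$, is an $\mathbb E_\infty$-map [Joa04]. View it as a nullhomotopy of $bu\to\Sigma\,sl_1E$. Applying $\rho$ gives an $\mathbb E_\infty$-map $f_0:\mathrm{MU}\to S$. The Todd orientation differs from the canonical rational orientation, whose Euler class is $\beta^{-1}z$, by the unit $(y-1)/z$. By naturality, $f_0$ has Euler class $\beta^{-1}z\cdot\rho((y-1)/z)$.

Now twist $f_0$ by $\gamma$, using the Thom diagonal:
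$$\mathrm{MU}\to\mathrm{MU}\otimes\mathbb S[BU]\xrightarrow{\ f_0\otimes\gamma\ }S\otimes S\to S.$$
This is a rationally commutative $\mathbb E_q$-map. Its Euler class is
$$\beta^{-1}z\cdot\rho\Bigl(\frac{y-1}{z}\,\theta\Bigr)=\beta^{-1}z\cdot\rho\Bigl(\frac{ax}{z}\Bigr)=\beta^{-1}ax.$$
The last equality holds because $ax/z$ is a series in $z^{p-1}$, and so is invariant under $\mu_{p-1}$.

This coordinate is $p$-typical, so the map on homotopy factors through Quillen's map. By Lemma A.2, modulo $p$ it sends $v_1$ to $\beta^{p-1}$ and $v_i$ to $t_i\beta^{p^i-1}$ for $i\ge2$. Hence $\mathrm{BP}_*/p\to\pi_*S/p$ is injective. Since $\pi_*S$ is torsion-free, $\mathrm{BP}_*\to\pi_*S$ is injective with torsion-free cokernel. $\square$

## References

- [AB19] O. Antolín-Camarena and T. Barthel, *A simple universal property of Thom ring spectra*, J. Topol. 12 (2019).
- [AHR10] M. Ando, M. Hopkins and C. Rezk, *Multiplicative orientations of KO-theory and of the spectrum of topological modular forms*, preprint (2010).
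- [BK22] P. Bhattacharya and N. Kitchloo, *The stable Adams conjecture and higher associative structures on Moore spectra*, Ann. of Math. 195 (2022).
- [BM11] M. Basterra and M. Mandell, *Homology of $E_n$ ring spectra and iterated THH*, Algebr. Geom. Topol. 11 (2011).
- [BM13] M. Basterra and M. Mandell, *The multiplication on BP*, J. Topol. 6 (2013).
- [BMMS86] R. Bruner, J. P. May, J. McClure and M. Steinberger, *$H_\infty$ ring spectra and their applications*, Lecture Notes in Math. 1176 (1986).
- [BSS20] S. Basu, S. Sagave and C. Schlichtkrull, *Generalized Thom spectra and their topological Hochschild homology*, J. Inst. Math. Jussieu 19 (2020).
- [Bur22] R. Burklund, *Multiplicative structures on Moore spectra*, arXiv:2203.14787.
- [CL25] S. Carmeli and K. Luecke, *Tate-valued characteristic classes II: Applications*, arXiv:2510.01488.
- [CM15] S. Chadwick and M. Mandell, *$E_n$ genera*, Geom. Topol. 19 (2015).
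- [Col82] R. Coleman, *Dilogarithms, regulators and $p$-adic $L$-functions*, Invent. Math. 69 (1982).
- [Fri26] E. Friedlander, *The stable Adams conjecture*, arXiv:2608.23797.
- [HA] J. Lurie, *Higher Algebra* (2017).
- [HRW22] J. Hahn, A. Raksit and D. Wilson, *A motivic filtration on the topological cyclic homology of commutative ring spectra*, arXiv:2206.11208.
- [HW18] J. Hahn and D. Wilson, *Quotients of even rings*, arXiv:1809.04723.
- [HY20] J. Hahn and A. Yuan, *Exotic multiplications on periodic complex bordism*, J. Topol. 13 (2020).
- [JN10] N. Johnson and J. Noel, *For complex orientations preserving power operations, $p$-typicality is atypical*, Topology Appl. 157 (2010).
- [Joa04] M. Joachim, *Higher coherences for equivariant K-theory*, in *Structured ring spectra*, London Math. Soc. Lecture Note Ser. 315 (2004).
- [Law18] T. Lawson, *Secondary power operations and the Brown–Peterson spectrum at the prime 2*, Ann. of Math. 188 (2018).
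- [Lur18] J. Lurie, *Elliptic cohomology II: Orientations* (2018).
- [MM65] J. Milnor and J. Moore, *On the structure of Hopf algebras*, Ann. of Math. 81 (1965).
- [Pri80] S. Priddy, *A cellular construction of BP and other irreducible spectra*, Math. Z. 173 (1980).
- [Rez06] C. Rezk, *The units of a ring spectrum and a logarithmic cohomology operation*, J. Amer. Math. Soc. 19 (2006).
- [Sen24] A. Senger, *The Brown–Peterson spectrum is not $\mathbb E_{2(p^2+2)}$ at odd primes*, arXiv:1710.09822.
- [Suk26] E. Sukarto, *Highly structured complex orientations are atypically $p$-typical*, arXiv:2612.10553.
- [Tat57] J. Tate, *Homology of Noetherian rings and local rings*, Illinois J. Math. 1 (1957).
- [Wil73] W. S. Wilson, *The $\Omega$-spectrum for Brown–Peterson cohomology, Part I*, Comment. Math. Helv. 48 (1973).
- [Wil75] W. S. Wilson, *The $\Omega$-spectrum for Brown–Peterson cohomology, Part II*, Amer. J. Math. 97 (1975).
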